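# Manin's conjecture for Pfaffian complete intersections

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Manin and Peyre, with a power saving and no exceptional set, for general complete intersections of linear Pfaffian hypersurfaces of degrees $d_1,\dots,d_R\geqslant 3$ in $\mathbb P^{n-1}_{\mathbb Q}$, as soon as
$$n>d_1^2+\cdots+d_R^2 .$$
These are terminal Fano varieties of Picard rank one. The proof uses neither a group action nor the circle method. It rests on an induction on scales which alternates between two families of lattices.

**Contents.** 1. Introduction and main results. 2. Notation. 3. Proof of Theorem 1.1. 4. Verification of Peyre's conjecture for $V$. Appendix: a general system is admissible.

## 1. Introduction and main results

### 1.1. Introduction

Fix integers $R\geqslant1$ and $d_1,\dots,d_R\geqslant3$, and put $D=d_1+\dots+d_R$. For each $i$, let $M_i(x)$ be a skew-symmetric matrix of size $2d_i$ whose entries are integral linear forms in $x=(x_1,\dots,x_n)$. Its Pfaffian $F_i=\operatorname{Pf}M_i$ is a form of degree $d_i$. We study the variety $V\subset\mathbb P^{n-1}_{\mathbb Q}$ defined by
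$$F_1(x)=\dots=F_R(x)=0. \tag{1.1}$$
If $n>\sum d_i^2$ and the matrices are general, $V$ is a Fano complete intersection of index $n-D$. It is singular at the points where one of the matrices has corank at least $4$. These varieties move in large families. Already for $R=1$ and $n=d^2+1$, the spaces of matrices form a Grassmannian of dimension $(d^2+1)(d^2-d-1)$, while changes of basis account for only $4d^2-1$ parameters.

The conjectures of Manin [FMT] and Peyre [Pe] predict the number of rational points of bounded height on a Fano variety. For equations of large degree in few variables, the known cases usually come from a large group of symmetries. Blomer, Brüdern and Salberger [BBS] for $d=3$, and then Destagnol [De] for all $d$, treated the hypersurface $\sum x_i/y_i=0$ of degree $d$ in $2d$ variables. It compactifies $\mathbb G_a^{d-1}\times\mathbb G_m^{d-1}$, and so lies between toric varieties [BT1] and compactifications of vector groups [CLT]. Takloo-Bighash, Tanimoto and Tschinkel [TTT] have recently extended this line of work to solvable groups, semi-simple groups and some spherical spaces.

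Without a group, the main tool is the circle method. For one form of degree $d$, Birch's theorem [Bi] requires the singular locus to have codimension greater than $(d-1)2^d$ in affine space. The refinement of Diao and Wurzinger [DW] is of the same order. A Pfaffian form is singular in codimension at most $6$, so these results do not apply to (1.1), however large $n$ may be. Quadratically many variables suffice for diagonal forms, by Vinogradov's mean value theorem [BDG, Wo]. They also suffice for smooth hypersurfaces over $\mathbb F_q(t)$ when $q$ is large and the characteristic exceeds $d$, by work of Hase-Liu [HL].

The inequality $n>\sum d_i^2$ has a geometric meaning. For a smooth complete intersection it says that the second Chern character is positive, a condition which de Jong and Starr [dJS] relate to rational simple connectedness. We prove the conjecture for general Pfaffian complete intersections in the whole of this range.

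### 1.2. Results

Let $\|\cdot\|$ be any norm on $\mathbb R^n$. If a rational point is represented by a primitive vector $x\in\mathbb Z^n$, its anticanonical height is $H(x)=\|x\|^{n-D}$. Put
$$N(B;V)=\#\{x\in V(\mathbb Q): H(x)\leqslant B\}.$$

**Theorem 1.1.** *Let $d_1,\dots,d_R\geqslant3$ and $n>d_1^2+\dots+d_R^2$. The affine space of systems $M=(M_1,\dots,M_R)$ contains a dense Zariski open subset $\mathcal U$, defined over $\mathbb Q$, with the following property. For every integral $M\in\mathcal U$, the variety $V$ is a terminal Fano complete intersection with class group $\mathbb Z$, and there are $c_V>0$ and $\delta>0$ such that*
$$N(B;V)=c_VB+O(B^{1-\delta})\qquad(B\geqslant1).$$
*The constant $c_V$ is the one predicted by Peyre.*

**Remarks.**

- The asymptotic formula holds for every system satisfying the three explicit conditions of Definition 2.1.
- The constant is given by (3.10). Section 4 identifies it with a product of local densities. Since $V$ is singular, Peyre's constant is understood in the form given by Batyrev and Tschinkel [BT2].
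- The Pfaffian structure is essential. We obtain nothing for general smooth complete intersections in this range, nor for the biprojective problem mentioned in [De].

As in Katznelson's work on singular matrices [Ka], we attach to $x$ a vector $y_i$ in the kernel of each $M_i(x)$. As in [De], we then count $x$ in a lattice for fixed $\mathbf y=(y_1,\dots,y_R)$. The difficulty is that $y_i$ has length about $\|x\|^{(d_i-1)/2}$, so this lattice may be very lopsided. Proposition 3.1 shows that lopsided lattices contribute little. It compares their contribution with the same count at a smaller scale, shrinking first $x$ and then $\mathbf y$. The resulting contraction inequality is in the spirit of those of Eskin, Margulis and Mozes [EMM]. The use of both projections is familiar from biprojective problems such as [BHB].

## 2. Notation

We write $|\cdot|$ for the Euclidean norm. Implied constants may depend on $M$ and on $\|\cdot\|$. Put
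$$m_i=2d_i,\qquad m=\sum_i m_i,\qquad \kappa_i=\frac{d_i-1}2,\qquad r=n-\sum_i(m_i-1),$$
so that
$$r+2\sum_i\kappa_i=r+D-R=n-D. \tag{2.1}$$

Let $s_i(x)=\dim\ker M_i(x)$, which is even. For a linear space $E$, let $s_i(E)=\min_{x\in E}s_i(x)$. Let $G_i(x)$ be the vector of principal sub-Pfaffians of order $m_i-2$ of $M_i(x)$, and let $G=G_1\otimes\dots\otimes G_R$. The coordinates of $G$ are forms of degree $D-R$, and
$$Z:=\{G=0\}=\{x: s_i(x)\geqslant4\text{ for some }i\}.$$
For $x\in\mathbb Z^n$, let $q(x)$ be the greatest common divisor of the coordinates of $G(x)$, with $q(x)=\infty$ if $x\in Z$.

The letter $\mathbf y$ always denotes a tuple of *non-zero* vectors $y_i$ with $m_i$ coordinates. It is called primitive if every $y_i$ is. We put
$$L_{\mathbf y}=\{x: M_1(x)y_1=0,\ \dots,\ M_R(x)y_R=0\}.$$

**Definition 2.1.** The system $M$ is *admissible* if the following conditions hold for every $\mathbf y$ over $\overline{\mathbb Q}$.

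- **(A1)** $\dim L_{\mathbf y}=r$.
- **(A2)** $Z\cap L_{\mathbf y}$ has codimension at least $2$ in $L_{\mathbf y}$.
- **(A3)** Every linear space $E\subset Z\cap L_{\mathbf y}$ has codimension greater than $\sum_i(s_i(E)-2)\kappa_i$ in $L_{\mathbf y}$.

For $E=0$, condition (A3) is the inequality $n>\sum d_i^2$. The Appendix shows that, conversely, a general system is admissible when this inequality holds. Until the Appendix we assume that $M$ is admissible.

For a lattice $\Lambda$ of rank $h$ with successive minima $\lambda_1\leqslant\dots\leqslant\lambda_h$, let $\Lambda(U)$ be the set of its vectors of length at most $U$. By reduction theory [Ca], we have $\det\Lambda\asymp\prod\lambda_j$, and there is a basis $(b_j)$ with $|\sum t_jb_j|\asymp\max|t_j|\lambda_j$. We call such a basis reduced. Consequently
$$\#\Lambda(U)\asymp\prod_{j\leqslant h}\max(1,U/\lambda_j), \tag{2.2}$$
with constants depending only on $h$. We also put
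$$\mathcal E(\Lambda,U)=\prod_{j<h}\max(1,U/\lambda_j).$$

**Lemma 2.2.** *Let $E$ be the span of $\Lambda(U)$.*

*(i) For $T\geqslant1$ we have $\#\Lambda(U)\ll T^{\dim E}\,\#\Lambda(U/T)$.*

*(ii) Let $f$ be a polynomial of degree at most $D$ which is not identically zero on $E$. Then $f$ is non-zero at $\gg\#\Lambda(U)$ points of $E\cap\Lambda(hDU)$.*

*(iii) Let $\mathcal K\subset\Lambda\otimes\mathbb R$ be a convex set of vectors of length $O(1)$. Let $\phi$ be a function on $\mathcal K$ whose size and Lipschitz constant are $O(1)$. Then, for every $k\geqslant1$ and $a\in\Lambda$,*
$$\sum_{x\in(a+k\Lambda)\cap U\mathcal K}\phi(x/U)=\frac{U^h}{k^h\det\Lambda}\int_{\mathcal K}\phi+O(\mathcal E(\Lambda,U)).$$

*Proof.* Part (i) follows from (2.2), because $\dim E$ is the number of $j$ with $\lambda_j\leqslant U$.

For (ii), choose independent vectors $v_j\in\Lambda$ of length $\lambda_j$ for $j\leqslant\dim E$, and consider the points $\sum t_jv_j$ with $|t_j|\leqslant DU/\lambda_j$. Each $t_j$ takes at least $2D+1$ values. By the Schwartz–Zippel lemma, $f$ is non-zero at half of these points at least.

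For (iii), if $k\lambda_h>U$, then the sum and the main term are both $O(\mathcal E(\Lambda,U))$. Otherwise, tile the space by the cells of a reduced basis of $k\Lambda$. They have diameter $O(k\lambda_h)$. The boundary cells and the variation of $\phi$ therefore contribute
$$\ll \frac{k\lambda_h}{U}\cdot\frac{U^h}{k^h\det\Lambda}\ll\mathcal E(\Lambda,U).\qquad\square$$

We shall use two families of lattices. For integral $\mathbf y$ and $x$, they are
$$\Lambda_{\mathbf y}=L_{\mathbf y}\cap\mathbb Z^n,\qquad K_i(x)=\ker M_i(x)\cap\mathbb Z^{m_i}.$$
When $F_i(x)=0$, we write $\mu_i(x)$ for the first minimum of $K_i(x)$.

Regard the coordinates $\ell_1,\dots,\ell_{m_i}$ of $M_i(x)y_i$ as linear forms in $x$. They satisfy $\sum_jy_{i,j}\ell_j=0$. It follows that
$$\Delta_i(y_i)=(-1)^j\,y_{i,j}^{-1}\bigwedge_{j'\neq j}\ell_{j'} \tag{2.3}$$
does not depend on $j$. Its coordinates are therefore integral forms of degree $m_i-2$ in $y_i$. Put $\Delta(\mathbf y)=\Delta_1(y_1)\wedge\dots\wedge\Delta_R(y_R)$.

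**Lemma 2.3.** *(i) For primitive $\mathbf y$, the integer $\gcd\Delta(\mathbf y)$ divides a fixed integer $k_0\geqslant 1$, and*
$$\det\Lambda_{\mathbf y}=\frac{|\Delta(\mathbf y)|}{\gcd\Delta(\mathbf y)}\asymp\prod_i|y_i|^{m_i-2}.$$

*(ii) Let $x\in\mathbb Z^n$ satisfy (1.1) and $|x|\leqslant X$, where $X\geqslant1$. Then $\det K_i(x)\ll X^{2\kappa_i}$, and $\mu_i(x)\leqslant C_1X^{\kappa_i}$ for a constant $C_1\geqslant1$. If $s_i(x)\geqslant4$, then $\mu_i(x)\ll X^{\kappa_i-1/2}$. If $x\notin Z$, then*
$$\prod_i\det K_i(x)=|G(x)|/q(x).$$

*Proof.* By (A1), the vector $\Delta(\mathbf y)$ never vanishes over $\overline{\mathbb Q}$, and it is a Plücker vector of the annihilator of $L_{\mathbf y}$. Part (i) follows from the Nullstellensatz and compactness.

For (ii), write $s=s_i(x)$. With suitable signs, the principal sub-Pfaffians of order $m_i-s$ form an integral Plücker vector of $\ker M_i(x)$. This gives the last formula and the bound $\det K_i(x)\ll X^{(m_i-s)/2}$. Minkowski's theorem then gives $\mu_i(x)\ll X^{(m_i-s)/(2s)}$. This exponent equals $\kappa_i$ for $s=2$. For $s\geqslant4$ it is at most $(d_i-2)/4\leqslant\kappa_i-1/2$. $\square$

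## 3. Proof of Theorem 1.1

In this section we prove the asymptotic formula. The assertions about the geometry of $V$ and about the constant are proved in Section 4.

### 3.1. Reduction to the affine cone

Let $\mathcal N(X)$ be the number of $x\in\mathbb Z^n$ satisfying (1.1) and $\|x\|\leqslant X$. It suffices to prove that
$$\mathcal N(X)=c\,X^{n-D}+O(X^{n-D-\delta'}) \tag{3.1}$$
for large $X$, with $c>0$ and $0<\delta'<1$. Indeed $n-D\geqslant7$, so Möbius inversion then gives the formula of Theorem 1.1 with $c_V=c/(2\zeta(n-D))$.

### 3.2. An upper bound

For $\mathbf Y=(Y_1,\dots,Y_R)$, define
$$P(X,\mathbf Y)=\sum_{\mathbf y\,:\ |y_i|\leqslant Y_i}\#\Lambda_{\mathbf y}(X).$$
The $y_i$ are non-zero integral vectors, not necessarily primitive, and $x=0$ is counted.

**Proposition 3.1.** *Let $\eta=1/(4m)$. For $X\geqslant1$ and $1\leqslant Y_i\ll X^{\kappa_i+\eta}$, we have*
$$P(X,\mathbf Y)\ll X^r\prod_iY_i^2 .$$

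*Proof.* Let $\rho\geqslant C_1$ be a parameter. For $X\geqslant1$, put
$$\Pi(X)=\sup_{1\leqslant Y_i\leqslant\rho X^{\kappa_i}}\frac{P(X,\mathbf Y)}{X^r\prod_iY_i^2}.$$
Let $C_0=rD$, let $T\geqslant2C_0$, and put $T_a=T^{(2r)^a}$ for $0\leqslant a\leqslant D$. Thus $T_a^r=T_{a+1}^{1/2}$. We claim that
$$\Pi(X)\leqslant C_2+C_2\sum_{a=1}^{D}T_a^{-1/2}\,\Pi(C_0X/T_a)\qquad(X\geqslant T_D), \tag{3.2}$$
where $C_2\geqslant 1$ is independent of $T$, $\rho$ and $X$. The implied constants in the proof of (3.2) are also independent of these three quantities.

Fix $X\geqslant T_D$ and $1\leqslant Y_i\leqslant\rho X^{\kappa_i}$. For a given $\mathbf y$, let $E_a$ be the span of $\Lambda_{\mathbf y}(X/T_a)$. These spaces decrease with $a$, so each $s_i(E_a)$ is non-decreasing. It is even and lies between $2$ and $2d_i$. The tuple $(s_i(E_a))_i$ therefore changes at most $D-R$ times, and we can choose $a<D$ with
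$$s_i(E_a)=s_i(E_{a+1})=:s_i\qquad(1\leqslant i\leqslant R).$$

*First case: $E_a=L_{\mathbf y}$.* All the minima of $\Lambda_{\mathbf y}$ are at most $X$, so $\#\Lambda_{\mathbf y}(X)\ll X^r/\det\Lambda_{\mathbf y}$. Write each $y_i$ as a multiple of a primitive vector. By Lemma 2.3(i), these $\mathbf y$ contribute
$$\ll X^r\prod_i\ \sum_{0<|y_i|\leqslant Y_i}\frac{Y_i}{|y_i|^{m_i-1}}\ll X^r\prod_iY_i^2 .$$

*Second case: $E_a\neq L_{\mathbf y}$.* The codimension $e$ of $E_a$ in $L_{\mathbf y}$ satisfies
$$e\geqslant1+\sum_i(s_i-2)\kappa_i. \tag{3.3}$$
This is clear if every $s_i$ equals $2$. Otherwise $E_a\subset Z$, and (3.3) follows from (A3), because each $(s_i-2)\kappa_i$ is an integer.

Two applications of Lemma 2.2(i) give
$$\#\Lambda_{\mathbf y}(X)\ll T_a^r\,\#\Lambda_{\mathbf y}(X/T_a)\ll T_{a+1}^{\,r-e+1/2}\,\#\Lambda_{\mathbf y}(X/T_{a+1}).$$
Put $X'=C_0X/T_{a+1}\geqslant1$. Apply Lemma 2.2(ii) to a product of sub-Pfaffians of orders $m_i-s_i$ which is not identically zero on $E_{a+1}$. This gives
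$$\#\Lambda_{\mathbf y}(X/T_{a+1})\ll\#\{x\in\Lambda_{\mathbf y}(X'): s_i(x)=s_i\text{ for all }i\}.$$
The case $E_{a+1}=0$ is included, the only such point being $x=0$.

We now sum over the $\mathbf y$ with given $a$ and $(s_i)$, and exchange the order of summation. Their contribution to $P(X,\mathbf Y)$ is
$$\ll T_{a+1}^{\,r-e+1/2}\sum_{\substack{|x|\leqslant X'\\ s_i(x)=s_i\ \forall i}}\ \prod_iK_i^*(x;Y_i), \tag{3.4}$$
where $K_i^*(x;U)$ is the number of non-zero vectors of $K_i(x)$ of length at most $U$.

Put $Y_i'=\min(Y_i,\rho X'^{\kappa_i})$, so that $Y_i'\geqslant 1$ and $1\leqslant Y_i/Y_i'\leqslant T_{a+1}^{\kappa_i}$. If $Y_i'<Y_i$, then $K_i^*(x;Y_i')\geqslant1$ by Lemma 2.3(ii). Applying Lemma 2.2(i) to $K_i(x)$, which has rank $s_i$, we get
$$K_i^*(x;Y_i)\ll(Y_i/Y_i')^{s_i}K_i^*(x;Y_i')\leqslant T_{a+1}^{(s_i-2)\kappa_i}(Y_i/Y_i')^2K_i^*(x;Y_i').$$
This bound is trivial if $Y_i'=Y_i$. By (3.3), the quantity (3.4) is therefore
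$$\ll T_{a+1}^{\,r-1/2}\,P(X',\mathbf Y')\prod_i(Y_i/Y_i')^2\ll T_{a+1}^{-1/2}\,\Pi(X')\,X^r\prod_iY_i^2 .$$
There are $O(1)$ choices of $a$ and $(s_i)$, so (3.2) follows.

Now fix $T$ with $T^{1/4}\geqslant2DC_2$. For $1\leqslant X\leqslant T_D$, a trivial estimate gives $\Pi(X)\leqslant C_3\rho^mX^{-1/4}$, with $C_3$ independent of $\rho$. We deduce that
$$\Pi(X)\leqslant2C_2+C_3\rho^mX^{-1/4}\qquad(X\geqslant1)$$
by induction on $\lfloor\log_2X\rfloor$. Indeed, for $X\geqslant T_D$ we have $1\leqslant C_0X/T_a\leqslant X/2$, so the right side of (3.2) is at most
$$C_2+DC_2T^{-1/4}\bigl(2C_2+C_3\rho^mX^{-1/4}\bigr).$$
The constants do not depend on $\rho$. For a given $X$ we may therefore take $\rho$ to be a constant multiple of $X^\eta$, which proves the proposition. $\square$

### 3.3. Passage to pairs $(x,\mathbf y)$

From now on $X$ is large, and
$$Y_i=X^{\kappa_i+\eta/2},\qquad\mathcal Y=\prod_iY_i^2 .$$
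The symbol $\sum^*_{\mathbf y}$ denotes a sum over primitive $\mathbf y$ with $|y_i|\leqslant Y_i$. We shall evaluate in two ways the sum
$$S=\sum_{\mathbf y}{}^{\!*}\sum_{\substack{x\in\Lambda_{\mathbf y}\\ \|x\|\leqslant X}}\frac{|G(x)|}{q(x)},$$
in which the terms with $x\in Z$ are zero.

**Lemma 3.2.** *We have*
$$S=\Bigl(\frac{\pi}{\zeta(2)}\Bigr)^{R}\,\mathcal Y\,\mathcal N(X)+O\bigl(\mathcal Y X^{n-D-\eta/3}\bigr).$$

*Proof.* In this proof, $x$ runs over the vectors counted by $\mathcal N(X)$. For $1\leqslant U_i\ll X^{\kappa_i}$, Proposition 3.1 gives
$$\#\{x:\mu_i(x)\leqslant U_i\text{ for all }i\}\ll X^r\prod_iU_i^2 .$$
Combining this with Lemma 2.3(ii) and (2.1), and summing dyadically for the second bound, we obtain
$$\#\{x: x\in Z\}\ll X^{n-D-1},\qquad\sum_x\prod_i\frac{X^{\kappa_i}}{\mu_i(x)}\ll X^{n-D}. \tag{3.5}$$

If $x\notin Z$, then $K_i(x)$ has rank $2$. It has $\pi U^2/\det K_i(x)+O(1+U/\mu_i(x))$ vectors of length at most $U$. Since $Y_i\geqslant\mu_i(x)$, Möbius inversion shows that the number of its primitive vectors of length at most $Y_i$ is
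$$\frac{\pi Y_i^2}{\zeta(2)\det K_i(x)}+O\Bigl(\frac{Y_i\log X}{\mu_i(x)}\Bigr).$$
Multiply by $\det K_i(x)\ll X^{2\kappa_i}$ and take the product over $i$. Since $X^{\kappa_i}/\mu_i(x)\gg1$, the contribution of $x$ to $S$ is
$$\mathcal Y\left(\Bigl(\frac{\pi}{\zeta(2)}\Bigr)^{R}+O\Bigl(X^{-\eta/3}\prod_i\frac{X^{\kappa_i}}{\mu_i(x)}\Bigr)\right).$$
The lemma now follows from (3.5). $\square$

For the second evaluation we fix $\mathbf y$ first. Choose $0<\gamma<1/2$ so small that $X_0=X^{1-2\gamma}$ satisfies $Y_i\leqslant X_0^{\kappa_i+\eta}$ for all $i$. By (2.2),
$$\mathcal E(\Lambda_{\mathbf y},X)\ll(X/X_0)^{r-1}\,\#\Lambda_{\mathbf y}(X_0).$$
Proposition 3.1 therefore gives a power saving in the sum of the lattice point errors:
$$\sum_{\mathbf y}{}^{\!*}\,\mathcal E(\Lambda_{\mathbf y},X)\ll X^{r-2\gamma}\,\mathcal Y. \tag{3.6}$$

### 3.4. Large values of $q(x)$

For primitive $\mathbf y$, let $\varrho_{\mathbf y}(k)$ be the proportion of $x\in\Lambda_{\mathbf y}/k\Lambda_{\mathbf y}$ with $G(x)\equiv0\pmod k$. It is multiplicative in $k$.

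**Lemma 3.3.** *There are $0<\sigma<1$ and a function $\varrho$, both independent of $\mathbf y$, such that $\varrho_{\mathbf y}\leqslant\varrho$ and*
$$\sum_{k>Q}\varrho(k)\ll Q^{-\sigma/2}\qquad(Q\geqslant1).$$

*Proof.* Conditions (A1) and (A2) are constructible. They therefore hold over every field of characteristic zero, and over $\overline{\mathbb F}_p$ for all large $p$. For such $p$ we have $\Lambda_{\mathbf y}/p\Lambda_{\mathbf y}=L_{\mathbf y}(\mathbb F_p)$. In this space, $G=0$ defines a subvariety of bounded degree and of codimension at least $2$. Hence $\varrho_{\mathbf y}(p^e)\ll p^{-2}$ for $e\geqslant 1$. Moreover, the restriction of $G$ to $\Lambda_{\mathbf y}$ has a coefficient prime to $p$.

For each remaining prime, the maximum of $|G|_p$ on $L_{\mathbf y}\cap\mathbb Z_p^n$ is a positive continuous function of the primitive $p$-adic tuple $\mathbf y$. By compactness it is bounded below.

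Let $f$ be a polynomial of degree at most $D$ in $r$ variables over $\mathbb Z_p$, with a unit coefficient. The set where $|f|_p\leqslant\varepsilon$ has measure $O_{r,D}(\varepsilon^{1/(rD)})$. In one variable this follows by factorising $f$, and the general case follows by induction. With $\sigma=1/(4rD)$, we obtain
$$\varrho_{\mathbf y}(p^e)\leqslant C\min(p^{-2},p^{-4\sigma e})\leqslant Cp^{-3/2-\sigma e}$$
for all $p$ and $e\geqslant 1$. Let $\varrho$ be the multiplicative function whose value at $p^e$ is the right side. The Euler product for $\sum k^{\sigma/2}\varrho(k)$ converges, which gives the lemma. $\square$

The next lemma is a version of Ekedahl's geometric sieve [Ek], uniform in $\mathbf y$.

**Lemma 3.4.** *Fix $0<\theta\leqslant\gamma$ and put $Q=X^\theta$. Then*
$$\sum_{\mathbf y}{}^{\!*}\,\#\{x\in\Lambda_{\mathbf y}:\|x\|\leqslant X,\ q(x)>Q\}\ll_\theta X^r\,\mathcal Y\,Q^{-\sigma/4}.$$

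*Proof.* If the last minimum of $\Lambda_{\mathbf y}$ exceeds $X^{1-\gamma}$, then there are $O(X^\gamma\mathcal E(\Lambda_{\mathbf y},X))$ vectors $x$. By (3.6), these $\mathbf y$ contribute $O(X^{r-\gamma}\mathcal Y)$.

For any other $\mathbf y$, take a reduced basis $(b_j)$ of $\Lambda_{\mathbf y}$. In this basis the vectors $x$ lie in a box $\mathcal B$ with sides $\gg X^\gamma$, and $\#\mathcal B\ll X^r/\det\Lambda_{\mathbf y}$. By Lemma 2.3(i), it suffices to show that $q(x)>Q$ for a proportion $O(Q^{-\sigma/4})$ of $\mathcal B$.

Suppose first that $Q<q(x)<\infty$ and that no prime factor of $q(x)$ exceeds $Q^{1/2}$. Then $q(x)$ has a divisor $k$ in $(Q^{1/2},Q]$. Since $k\leqslant X^\gamma$, the proportion of such $x$ is
$$\ll\sum_{k>Q^{1/2}}\varrho(k)\ll Q^{-\sigma/4}.$$

In the remaining case, a prime $p>Q^{1/2}$ divides $G(x)$. By (A2), there are a coordinate $G_0$ of $G$ and a vector $b=\sum\beta_jb_j$, with integers $\beta_j=O(1)$, such that $G_0(b)\neq0$. Only $O_\theta(1)$ primes $p>Q^{1/2}$ divide $G_0(b)$. The restriction of $G$ to $\Lambda_{\mathbf y}$ is non-zero modulo each of them. Each therefore accounts for a proportion $O(Q^{-1/2}+X^{-\gamma})$ of $\mathcal B$.

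For the other primes we use lines in the direction $b$. By (A2), some such line in $L_{\mathbf y}$ misses $Z$ over $\overline{\mathbb Q}$. Hence there is a linear combination $G'$ of the coordinates of $G$, with bounded integral coefficients, for which
$$\mathcal R(x)=\operatorname{Res}_t\bigl(G_0(x+tb),G'(x+tb)\bigr)$$
is not identically zero on $L_{\mathbf y}$.

Let $\tau=\lceil X^\gamma\rceil$. Each point of $\mathcal B$ can be written in $\tau$ ways as $x+tb$, with $0\leqslant t<\tau$ and $x$ in a bounded dilate of $\mathcal B$. The polynomial $\mathcal R$ has bounded degree, so it vanishes at a proportion $O(X^{-\gamma})$ of these $x$.

For the other $x$, a prime dividing $G(x+tb)$ divides the non-zero integer $\mathcal R(x)$, which has size at most $X^{O(1)}$. This leaves $O_\theta(1)$ primes $p>Q^{1/2}$. If $p\nmid G_0(b)$, then $G_0(x+tb)\equiv0\pmod p$ has $O(1+\tau/p)$ solutions with $0\leqslant t<\tau$. The total proportion is again $O_\theta(Q^{-1/2}+X^{-\gamma})$. $\square$

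### 3.5. Proof of the asymptotic formula

Let $g$ be the multiplicative function with $g(p^e)=p^{-e}-p^{1-e}$ for $e\geqslant1$. Then $|g|\leqslant1$ and $1/q=\sum_{k\mid q}g(k)$. Truncating this sum at $k\leqslant Q=X^\theta$ changes only the terms of $S$ with $q(x)>Q$. It changes each of them by $O_\varepsilon(X^{D-R+\varepsilon})$. By Lemma 3.4,
$$S=\sum_{k\leqslant Q}g(k)\sum_{\mathbf y}{}^{\!*}\sum_{\substack{x\in\Lambda_{\mathbf y},\ \|x\|\leqslant X\\ k\mid G(x)}}|G(x)|+O\bigl(X^{n-D}\mathcal YQ^{-\sigma/5}\bigr). \tag{3.7}$$

Define a volume form $\omega_{\mathbf y}$ on $L_{\mathbf y}$ by $dx=\omega_{\mathbf y}\wedge\Delta(\mathbf y)$. Over $\mathbb R$ it gives Euclidean measure divided by $|\Delta(\mathbf y)|$. Over $\mathbb Q_p$ it gives mass $|\Delta(\mathbf y)|_p^{-1}$ to $L_{\mathbf y}\cap\mathbb Z_p^n$. Put
$$J(\mathbf y)=\int_{x\in L_{\mathbf y}(\mathbb R),\ \|x\|\leqslant1}|G(x)|\,|\omega_{\mathbf y}|,\qquad a_k(\mathbf y)=\varrho_{\mathbf y}(k)\gcd\Delta(\mathbf y).$$
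By Lemmas 2.2(iii) and 2.3(i), the inner sum in (3.7) equals
$$X^{n-D}a_k(\mathbf y)J(\mathbf y)+O\bigl(k^rX^{D-R}\mathcal E(\Lambda_{\mathbf y},X)\bigr).$$
By (3.6), these errors total $O(Q^{r+1}X^{n-D-2\gamma}\mathcal Y)$.

It remains to sum over $\mathbf y$. The function $J$ is homogeneous of degree $2-m_i$ in $y_i$. In polar coordinates,
$$J(\mathbf y)=\frac1{(n-D)|\Delta(\mathbf y)|}\int_{u\in L_{\mathbf y}(\mathbb R),\ |u|=1}\frac{|G(u)|}{\|u\|^{n-D}}\,du .$$
Since $L_{\mathbf y}$ varies smoothly with $\mathbf y$, the function $J$ is Lipschitz on the product of the unit spheres.

The function $a_k$ is bounded and depends only on $\mathbf y$ modulo $k_0k$. Indeed, this class determines $\gcd\Delta(\mathbf y)$ and the primitive Plücker vector of $\Lambda_{\mathbf y}$ modulo $k$.

Let $\phi$ be a function on $\mathbb R^h\smallsetminus\{0\}$, with $h\geqslant6$, which is homogeneous of degree $2-h$ and Lipschitz on the unit sphere. Uniformly in the class $a$ modulo $k'$, we have
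$$\sum_{\substack{y\text{ primitive},\ |y|\leqslant Y\\ y\equiv a\ (k')}}\phi(y)=\operatorname{vol}\{y\in\widehat{\mathbb Z}^h\text{ primitive},\ y\equiv a\ (k')\}\int_{|y|\leqslant Y}\phi+O(Y) \tag{3.8}$$
for $Y\geqslant1$. To see this, note that the gradient of $\phi$ is $O(|y|^{1-h})$. The sum over all non-zero $y$ in a class with $|y|\leqslant U$ thus differs from the corresponding integral by $O(1+U)$. In the Möbius inversion, the term of index $e$ carries the summable weight $e^{2-h}$, and (3.8) follows.

Apply (3.8) to $y_1,\dots,y_R$ in turn, noting that $Y_i\geqslant X$. We obtain
$$\sum_{\mathbf y}{}^{\!*}\,a_k(\mathbf y)J(\mathbf y)=\mathcal Y\bigl(\bar a_k\,\mathfrak I+O(k^m/X)\bigr),\qquad\mathfrak I=\int_{|y_i|\leqslant1}J(\mathbf y)\,d\mathbf y .$$
Here $\bar a_k$ is the integral of $a_k$ over the primitive tuples with coordinates in $\widehat{\mathbb Z}$. By Lemma 3.3 we have $\bar a_k\ll\varrho(k)$, so completing the sum over $k$ costs $O(Q^{-\sigma/2})$. Since $\sum_{p^e\mid G(x)}g(p^e)=|G(x)|_p$, we have
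$$\sum_{k\geqslant1}g(k)\bar a_k=\prod_p\mathfrak S_p,\qquad\mathfrak S_p=\int_{\substack{y_i\in\mathbb Z_p^{m_i}\\ \text{primitive}}}\ \int_{L_{\mathbf y}\cap\mathbb Z_p^n}|G(x)|_p\,|\omega_{\mathbf y}|_p\,d\mathbf y. \tag{3.9}$$
By (A2), the numbers $\mathfrak I$ and $\mathfrak S_p$ are positive. Also $\mathfrak S_p=1+O(p^{-2})$, so the product is positive.

Choose $\theta$ with $(r+1)\theta\leqslant\gamma$ and $(m+1)\theta\leqslant1/2$. Then
$$S=\mathcal YX^{n-D}\Bigl(\mathfrak I\prod_p\mathfrak S_p+O(X^{-\delta''})\Bigr)$$
for some $\delta''>0$. Comparison with Lemma 3.2 gives (3.1). This proves the asymptotic formula of Theorem 1.1, with
$$c_V=\frac1{2\zeta(n-D)}\Bigl(\frac{\zeta(2)}{\pi}\Bigr)^{R}\,\mathfrak I\prod_p\mathfrak S_p>0. \tag{3.10}$$

## 4. Verification of Peyre's conjecture for $V$

### 4.1. The singularities of $V$

Let $\mathcal P_d$ be the affine hypersurface of singular skew-symmetric matrices of size $2d$. Consider the pairs $(A,K)$ in which $K$ is a plane contained in $\ker A$. They form a vector bundle over $\operatorname{Gr}(2,2d)$, which is a resolution of $\mathcal P_d$. It is an isomorphism over the matrices of corank $2$, and the rest is a single irreducible divisor.

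Near a matrix of corank $4$, taking Schur complements identifies $\mathcal P_d$ with the product of a smooth variety and the quadric cone $\mathcal P_2\subset\mathbb A^6$. There the resolution is the blow-up of the vertex, which has discrepancy $3$. Thus $\mathcal P_d$ is terminal and singular in codimension $5$. The same is true of $\prod_i\mathcal P_{d_i}$.

The evaluation map $(M,x)\mapsto(M_i(x))_i$ is smooth on $x\neq0$. Pull the resolution back along this map, and apply generic smoothness to the projection to $M$. We find that, for general $M$, the variety $V$ is a terminal complete intersection which is smooth in codimension $4$.

By Grothendieck's theorems [Gr, XI 3.14 and XII 3.7], a local complete intersection which is regular in codimension $3$ is locally factorial, and a projective complete intersection of dimension at least $3$ has Picard group generated by $\mathcal O(1)$. Hence the geometric class group of $V$ is $\mathbb Z\cdot\mathcal O(1)$. By adjunction, $-K_V=\mathcal O(n-D)$.

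We take for $\mathcal U$ a dense open set, defined over $\mathbb Q$, on which these properties hold and $M$ is admissible. It exists by Proposition A.1.

### 4.2. Conjectural form of the constant

For a terminal Fano variety of Picard rank one, the predicted constant is $\alpha\beta\tau$, the Tamagawa measure being taken on the smooth locus [Pe, BT2]. By Section 4.1,
$$\alpha=\frac1{n-D},\qquad\beta=1.$$

Let $W$ be the complement of $Z$ in the affine cone over $V$, and let
$$\mathcal W=\{(x,\mathbf y): x\in L_{\mathbf y}\smallsetminus Z\}.$$
By (A1), $\mathcal W$ is open in a vector bundle over an open subset of affine space. It is also open in the vector bundle $\bigoplus_i\ker M_i(x)$ over $W$. Hence $V$ is stably rational over $\mathbb Q$. Its smooth locus therefore satisfies weak approximation, and there is no Brauer–Manin condition. So $\tau=\tau_\infty\prod_p(1-p^{-1})\tau_p$.

Let $\omega_F$ be the Leray form on $W$, defined by $dx=\omega_F\wedge dF_1\wedge\dots\wedge dF_R$. Put
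$$\sigma_\infty=\int_{x\in W(\mathbb R),\ \|x\|\leqslant1}|\omega_F|,\qquad\sigma_p=\int_{W(\mathbb Q_p)\cap\mathbb Z_p^n}|\omega_F|_p .$$
The form $\omega_F$ is homogeneous of degree $n-D$. Integration along the lines of the cone, as in [Pe, §5], gives
$$\tau_\infty=\frac{n-D}{2}\,\sigma_\infty,\qquad(1-p^{-1})\tau_p=(1-p^{D-n})\sigma_p .$$
Therefore
$$c_{\rm Peyre}=\frac{\sigma_\infty}{2\zeta(n-D)}\prod_p\sigma_p. \tag{4.1}$$

### 4.3. Transformation of the constant obtained in Section 3

**Lemma 4.1.** *We have $\mathfrak I=\pi^R\sigma_\infty$ and $\mathfrak S_p=(1-p^{-2})^R\sigma_p$.*

*Proof.* For $x\in W$, let $\omega_{x,i}$ be the area form on $\ker M_i(x)$ which takes the value $1$ on the Plücker vector $G_i(x)$. We claim that, on $\mathcal W$,
$$\omega_{\mathbf y}\wedge d\mathbf y=\pm\,\omega_F\wedge\omega_{x,1}\wedge\dots\wedge\omega_{x,R}. \tag{4.2}$$

The change of variables can be made for one index $i$ at a time. We drop this index and write $h=m_i$. After permuting coordinates, we may assume near a given point that $y_h\neq0$, and that the upper left block $M'$ of size $h-2$ has Pfaffian $f\neq0$.

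Write $\ell_j=(M(x)y)_j$. By (2.3), the left side of (4.2) is obtained by dividing $\pm y_h\,dx\,dy$ by $d\ell_1\cdots d\ell_{h-1}$. Replacing the variables $y_1,\dots,y_{h-2}$ by $\ell_1,\dots,\ell_{h-2}$ introduces the factor $(\det M')^{-1}=f^{-2}$. The Schur complement of $M'$ is a skew-symmetric matrix of size $2$ with Pfaffian $F/f$. Hence $\ell_{h-1}=y_hF/f$ on the locus $\ell_1=\dots=\ell_{h-2}=0$. The quotient form is therefore
$$\pm\,y_h\cdot f^{-2}\cdot\frac f{y_h}\cdot\frac{dx}{dF}\wedge dy_{h-1}\wedge dy_h=\pm\,\frac{dx}{dF}\wedge\frac{dy_{h-1}\wedge dy_h}{f}.$$
Since $\pm f$ is the Plücker coordinate of index $(h-1,h)$, this proves (4.2). Together with (A1), the same calculation shows that the $dF_i$ are independent on $W$.

For $\omega_{x,i}$, the real unit disc has measure $\pi/|G_i(x)|$. The set of primitive $p$-adic vectors has measure $(1-p^{-2})/|G_i(x)|_p$. The norm of $G$ is the product of the norms of the $G_i$ at every place, so both formulas follow from Fubini's theorem. $\square$

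### 4.4. Conclusion

Substituting Lemma 4.1 into (3.10) gives (4.1). Thus $c_V=c_{\rm Peyre}$, which completes the proof of Theorem 1.1.

## Appendix: a general system is admissible

We work over $\overline{\mathbb Q}$.

**Proposition A.1.** *If $d_i\geqslant3$ for all $i$ and $n>\sum d_i^2$, the systems which are not admissible lie in a proper closed subset of the space of systems.*

The set of these systems is stable under the Galois group, so its closure is defined over $\mathbb Q$.

We first treat a single matrix. Let $\mathcal S$ be the space of skew-symmetric matrices of size $2d$, with $d\geqslant3$. For $y\neq0$, the subspace $\mathcal S_y$ of matrices which annihilate $y$ has codimension $2d-1$. It is the space of skew-symmetric matrices of size $2d-1$. In that space, corank $2l+1$ is a condition of codimension $l(2l+1)$.

**Lemma A.2.** *Let $0\leqslant k\leqslant d-1$ and $j=1+k(d-1)+u$, with $u\geqslant0$. Let $\mathcal B$ be the set of linear maps $\overline{\mathbb Q}^{\,j}\to\mathcal S$ whose image lies in some $\mathcal S_y$ and has maximal rank exactly $2k$. Then*
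$$\operatorname{codim}\mathcal B\geqslant j\bigl(d^2-k(d-1)\bigr)+\epsilon,\qquad\epsilon=\begin{cases}-(2d-1)&\text{if }k=d-1,\\ 3u+1&\text{if }k\leqslant d-2.\end{cases}$$

*Proof.* Let $z_1,\dots,z_j$ be the images of the basis vectors. There are $2d-1$ parameters for $y$, and the conditions $z_a\in\mathcal S_y$ have codimension $j(2d-1)$. This settles the case $k=d-1$.

Now let $l=d-1-k\geqslant1$. Each component of $\mathcal B$ is stable under $\mathrm{GL}_j$, so in computing its dimension we may assume that $z_1$ has rank $2k$. This imposes $l(2l+1)$ further conditions. For $z$ in the image, write in a suitable basis of $\overline{\mathbb Q}^{\,2d}/\langle y\rangle$
$$z_1=\begin{pmatrix}J&0\\0&0\end{pmatrix},\qquad z=\begin{pmatrix}A&C\\-C^{t}&A'\end{pmatrix},$$
where $J$ is invertible of size $2k$. Following the classical argument of Flanders [Fl], we use that $z_1+\xi z$ has rank at most $2k$ for every scalar $\xi$. Its Schur complement $\xi A'+\xi^2C^t(J+\xi A)^{-1}C$ vanishes, so
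$$A'=0,\qquad C^tJ^{-1}C=0.$$

The first equation imposes $(j-1)l(2l+1)$ conditions on $z_2,\dots,z_j$. For the second, let $c_1,\dots,c_{2l}$ be the first $2l$ columns of $C$, and put $h=2kl$. The expression $\sum_{a\leqslant l}c_{2a-1}^tJ^{-1}c_{2a}$ is a non-degenerate quadratic form in $2h$ variables, and it vanishes on the whole image. The $j-1$ vectors given by $z_2,\dots,z_j$ therefore lie in a maximal isotropic subspace. Such subspaces have dimension $h$ and depend on $\binom h2$ parameters. This imposes at least $(j-1)h-\binom h2$ more conditions. Altogether,
$$\operatorname{codim}\mathcal B\geqslant(j-1)(2d-1)+jl(2l+1)+2kl(j-1)-kl(2kl-1).$$

Subtracting $j(d^2-k(d-1))=j(2d-1+l(d-1))$ from the right side leaves
$$uld+kl\bigl(d(d-1)-2kl\bigr)+l(l+1)-(2d-1).$$
The first term is at least $3u$. If $k=0$, the other terms sum to $d^2-3d+1\geqslant1$. If $k\geqslant1$, then $2kl\leqslant(d-1)^2/2$ gives $d(d-1)-2kl\geqslant2(d-1)$. Since $l(l+1)\geqslant2$, the other terms again sum to at least $1$. $\square$

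*Proof of Proposition A.1.* Condition (A1) says that the map $x\mapsto(M_i(x)y_i)_i$ is onto $\bigoplus_iy_i^\perp$. Intersecting a cone with a linear subspace neither increases its codimension nor decreases the coranks. It follows that $M$ is admissible if its restriction to a subspace of the variables is admissible. We may therefore assume that
$$n=1+\sum_id_i^2,\qquad r=1+\sum_i(d_i-1)^2 .$$

*Condition (A1).* If it fails, there are decomposable bivectors $y_i\wedge y_i'$, not all zero, such that $\sum_i(y_i')^tM_i(x)y_i=0$ for all $x$. Each such tuple imposes $n$ conditions on $M$. Up to a common scalar, the tuples form a variety of dimension $\sum_i(4d_i-3)-1<n$. So (A1) holds for general $M$.

*Condition (A3).* Write $s_i(E)=2d_i-2k_i$. The condition says that $\dim E\leqslant\sum_ik_i(d_i-1)$. If it fails, take a counterexample $E$ of least dimension $j$. Its hyperplanes satisfy the condition, so
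$$j=1+\sum_ik_i(d_i-1).$$
For a fixed $E$, Lemma A.2 shows that the corresponding systems have codimension at least
$$j\sum_i\bigl(d_i^2-k_i(d_i-1)\bigr)+\sum_i\epsilon_i=j(n-j)+\sum_i\epsilon_i .$$

Let $I$ be the set of $i$ with $k_i=d_i-1$. These are the only indices with $\epsilon_i<0$. Since $E\subset Z$, there is an index $i_0\notin I$, and for this index $u\geqslant\sum_{i\in I}(d_i-1)^2$. Hence
$$\sum_i\epsilon_i\geqslant1+\sum_{i\in I}\bigl(3(d_i-1)^2-(2d_i-1)\bigr)>0.$$
The space $E$ moves in a Grassmannian of dimension $j(n-j)$, and there are finitely many choices of $(k_i)$. So (A3) holds for general $M$.

*Condition (A2).* Assume (A1) and (A3). Then $E=L_{\mathbf y}$ has dimension $r$ and is not contained in $Z$. If (A2) fails, then for some $i$ the locus $s_i\geqslant4$ contains a hypersurface of $E$.

The choice of $(E,\mathbf y)$ involves $r(n-r)+\sum_i(2d_i-1)$ parameters, and the inclusion $E\subset L_{\mathbf y}$ imposes $r(n-r)$ conditions on $M$. Let $z_1,\dots,z_r\in\mathcal S_{y_i}$ be the images under $M_i$ of a basis of $E$. Let $Z'\subset\mathcal S_{y_i}$ be the cone of matrices of rank at most $2d_i-4$, which has codimension $3$. As in Lemma A.2, we may assume that $z_1\notin Z'$.

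Every plane in $E$ meets the hypersurface in a non-zero vector. Each of $z_2,\dots,z_r$ therefore lies in $Z'+\overline{\mathbb Q}z_1$, which has codimension at least $2$. This imposes at least
$$2(r-1)=\sum_i2(d_i-1)^2>\sum_i(2d_i-1)$$
further conditions. So (A2) holds for general $M$. $\square$
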